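\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\codim}{codim}

\title{Classification of Simple Finite Dimensional\\ Lie Algebras in Characteristic 2 Is Wild}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over any algebraically closed field of characteristic 2, the classification of simple finite dimensional Lie algebras is shown to contain the classification of pairs of matrices up to simultaneous similarity. The same is proved for simple finite dimensional Lie superalgebras in every odd characteristic. The examples are deforms of the Lie superalgebra of exact divergence-free polyvector fields, whose parity is forgotten in characteristic 2. For each $m\geq 9$, this yields a family of simple Lie algebras of dimension $2^{m-1}(2^m-1)$ whose isomorphism classes are the orbits of $\Sp(2m)$ on the lines of its $2^m$-dimensional spinor module.
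\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Throughout, $\K$ is an algebraically closed field, $p=\operatorname{char}\K>0$, and all algebras are finite dimensional. Two pairs $(X,Y)$ and $(X',Y')$ of $n\times n$ matrices are \emph{similar} if $X'=SXS^{-1}$ and $Y'=SYS^{-1}$ for an invertible $S$. A classification problem is \emph{wild} if it contains the problem of classifying such pairs up to similarity, for all $n$.

For $p>3$, the simple Lie algebras were classified by Block, Wilson, Strade and Premet, see \cite{PS,St}. The most delicate isomorphism problem in their list, that of Hamiltonian algebras, leads to a matrix problem which Skryabin \cite{Sk} found to be tame. For $p=2$ and $3$, it has been an open question whether a complete classification can be achieved at all, see the last section of \cite{PS}. The corresponding problem for simple Lie superalgebras is discussed in \cite{L}.

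\subsection{Main results}

\begin{enumerate}\itemsep=0pt
\item We construct simple Lie algebras (for $p=2$) and simple Lie superalgebras (for $p>2$), denoted by $\g(h)$, whose bracket depends on a parameter $h$.
\item We solve the isomorphism problem for the $\g(h)$.
\item We deduce that classification up to isomorphism is wild, in the following precise sense.
\end{enumerate}

\begin{Theorem}[Sections \ref{Sodd} and \ref{Stwo}]\label{Twild}
For every $n$, there are a finite dimensional (super)space and brackets $[\cdot,\cdot]_{X,Y}$ on it, indexed by the pairs $(X,Y)$ of $n\times n$ matrices over $\K$, such that:
\begin{enumerate}\itemsep=0pt
\item The structure constants are polynomials of degree $\leq 1$ in the entries of $X$ and $Y$.
\item Each bracket defines a simple Lie algebra if $p=2$, and a simple Lie superalgebra if $p>2$.
\item Two of these (super)algebras are isomorphic if and only if the corresponding pairs are similar.
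\end{enumerate}
\end{Theorem}

For $p=2$, the whole family is described as follows.

\begin{Theorem}[Section \ref{Stwo}]\label{Tspin}
Let $p=2$ and $m\geq 9$. To every line in the $2^m$-dimensional spinor module of $\Sp(2m)$ there corresponds a simple Lie algebra of dimension $2^{m-1}(2^m-1)$. Two lines give isomorphic algebras if and only if they lie in one $\Sp(2m)$-orbit.
\end{Theorem}

\begin{Corollary}\label{Ccount}
Let $p=2$, $m\geq 9$, $d=2^{m-1}(2^m-1)$ and $r=2^m-1-m(2m+1)$. The simple Lie algebras of dimension $d$ depend on at least $r$ parameters. Over $\F_2$, there are at least $2^r$ non-isomorphic absolutely simple Lie algebras of dimension $d$.
\end{Corollary}

Observe that $r\sim\sqrt{2d}$. In the earlier families known to us, the number of parameters is bounded by a power of $\log d$.

\subsection{Characteristic 2}

We use an idea of Bouarroudj, Grozman and Leites \cite{BGL}.

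The idea is that, for $p=2$, parity is a label which can be attached to the generators of an algebra or removed from them. In \cite{BGL} it is attached, and Lie algebras become Lie superalgebras. We remove it. The Buttin bracket of polyvector fields then becomes an ordinary Lie bracket, and the parameters of its deformations no longer have to be even.

A simple algebra may have non-simple relatives, which have a center or extra derivations; examples appear in \cite{BGL}. We deform such a relative, not the simple algebra itself. The deform turns out to be simple, and what was the central element records the parameter.

A similar phenomenon occurs for the pair of orthogonal series $\mathfrak o_\Pi$ and $\mathfrak o_{\rm I}$ of \cite[Sections 3 and 6]{BGL}. For $p=2$ and an invertible symmetric matrix $S$ of even size, the bracket $aSb+bSa$ on zero-diagonal symmetric matrices has a center if the diagonal of $S$ vanishes, and loses it otherwise. All non-zero diagonals give the same algebra. In our setting a homology class plays the role of the diagonal, and the group acting on these classes is small.

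\subsection{Related results}

1) Parametric families of simple Lie algebras for $p=2$ first appeared in \cite{WK}. For further examples, see \cite{Kap,Ei,GZ,KKC,BGLLS}. The classification of simple Lie superalgebras for $p=2$ is reduced to that of simple Lie algebras and their $\mathbb Z/2$-gradings in \cite{BLLS}.

2) The undeformed algebra $\g(0)$ is a relative of the known series $SHO$, also denoted by $\mathfrak{sle}$. See \cite{LH} for odd $p$, and \cite{BGLLS}, where parity is systematically forgotten, for $p=2$. Deforming $SHO$ by changing the volume element is also a known device. Over $\mathbb C$, the product of all odd indeterminates gives Kochetkov's deform $SHO^\sim$, see \cite{CK}; for its analog for $p=2$, see \cite{BGLLS}. This corresponds to our $h=e_\varnothing$. The description of the bracket by a second order operator goes back to Batalin, Vilkovisky and Koszul \cite{Ko}, and the relation between volume elements and differential forms is due to Khudaverdian \cite{Kh}. What is new here, as far as we know, is the use of the remaining homology classes, the isomorphism theorem, and its consequences.

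3) Wildness of tensors of order three is well known \cite{BS,FGS}. Section \ref{Stri} proves the version we need, in all characteristics, by the usual method of adding summands of distinct multiplicities.

\begin{Remarks}
1) Theorem \ref{Twild} concerns isomorphism classes. It does not exclude a coarser description of simple algebras as deforms of a list of standard ones, as proposed in \cite{L}. Indeed, every $\g(h)$ is a deform of $\g(0)$.

2) We prove nothing about Lie \emph{algebras} for $p=3$.
\end{Remarks}

\section{Basics: The odd Laplacian on truncated polynomials}

\subsection{General notation}

Fix $m\geq 9$. Let
\[
\A=\K[x_1,\dots,x_m]/(x_1^p,\dots,x_m^p)\otimes\Lambda(\xi_1,\dots,\xi_m).
\]
If $p>2$, the $x_i$ are even, the $\xi_i$ are odd, and $|f|$ is the parity of $f$. All subspaces and bases are then assumed homogeneous with respect to parity, and all isomorphisms are even.

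\emph{If $p=2$, parity is ignored}: all signs equal $1$, the prefix ``super'' is dropped, and subspaces and isomorphisms are arbitrary.

The $x_i$ and $\xi_i$ are called \emph{coordinates}, of \emph{index} $i$. Set $x_i^*=\xi_i$ and $\xi_i^*=x_i$. Each coordinate has degree $1$, and superscripts denote homogeneous components. Thus $\A=\A^0\oplus\dots\oplus\A^{pm}$. Put $V=\A^1$, so $\dim V=2m$.

Let $\int f$ be the coefficient in $f$ of the monomial of degree $pm$. A monomial is a multiple of a partial derivative of a monomial exactly when its degree is less than $pm$. Hence
\begin{equation}\label{Aprime}
\A':=\Big\{f\ \Big|\ \int f=0\Big\}=\sum_i\partial_{x_i}\A+\sum_i\partial_{\xi_i}\A.
\end{equation}

\subsection{The bracket}

The operator $\Delta=\sum_i\partial_{x_i}\partial_{\xi_i}$ has degree $-2$, and $\Delta^2=0$. Set
\begin{equation}\label{BV}
\begin{split}
(f,g)&:=\Delta(fg)-\Delta(f)g-(-1)^{|f|}f\Delta(g)\\
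&\phantom{:}=\sum_i\big(\partial_{\xi_i}f\,\partial_{x_i}g+(-1)^{|f|}\partial_{x_i}f\,\partial_{\xi_i}g\big).
\end{split}
\end{equation}
The operator $(f,\cdot)$ is a derivation of $\A$ of parity $|f|+1$.

The \emph{Buttin} (or Schouten) \emph{bracket} $\{f,g\}=(-1)^{|f|}(f,g)$ makes $\A$, with reversed parity, a Lie superalgebra. For $p=2$, it is the usual Poisson bracket in $2m$ indeterminates, and $\A$ is a Lie algebra. The constants are central, and $\{\A^i,\A^j\}\subset\A^{i+j-2}$.

The form $\omega(v,w)=\{v,w\}\in\K$ on $V$ is non-degenerate. For $v\in V$, put $D_v=\{v,\cdot\}$. For a coordinate $z$, we have $D_z=\pm\partial_{z^*}$. This gives \emph{transitivity}:
\begin{equation}\label{trans}
\text{if $f\in\A^i$, $i\geq 1$, and $\{V,f\}=0$, then $f=0$.}
\end{equation}

\subsection{Homology}

Let $Z=\operatorname{Ker}\Delta$, $B=\operatorname{Im}\Delta$ and $H=Z/B$. The class of $h\in Z$ in $H$ is denoted by $\bar h$. For $I\subset\{1,\dots,m\}$, set
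\[
e_I=\prod_{i\in I}x_i^{p-1}\prod_{i\notin I}\xi_i\in Z,\qquad \deg e_I=m+(p-2)|I|.
\]

\begin{Lemma}\label{Lhom}
\begin{enumerate}\itemsep=0pt
\item The $\bar e_I$ form a basis of $H$. Consequently, $\dim B=2^{m-1}(p^m-1)$ and $B^i=Z^i$ for $i<m$. The highest non-zero component of $B$ is $B^{pm-2}$, and it is one-dimensional.
\item If $b\in B$ and $z\in Z$, then $\int bz=0$. If $h\in Z\setminus B$, then $\int he_J\neq 0$ for some $J$.
\item The span $B\cdot B$ of products of two elements of $B$ contains $\A'$.
\item The $B^2$-module $V$ is irreducible.
\end{enumerate}
\end{Lemma}

\begin{proof}
1) The complex $(\A,\Delta)$ is the tensor product of $m$ complexes $\K[x]/(x^p)\otimes\Lambda(\xi)$ with differential $x^a\xi\mapsto ax^{a-1}$. The homology of each factor has basis $\xi$, $x^{p-1}$. Now apply the K\"unneth formula and the equality $\dim\A=2\dim B+\dim H$. Since $Z^{pm}=0$, the space $B^{pm-2}=\Delta\A^{pm}$ is a line.

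2) By \eqref{Aprime} we may integrate by parts, so $\int\Delta(u)z=\pm\int u\Delta(z)=0$. Further, $\int e_Ie_J=\pm1$ if $J$ is the complement of $I$, and $\int e_Ie_J=0$ otherwise.

3) By 1), $B$ contains $1$ and $V$. For a coordinate $z$ and $u\in\A$, formula \eqref{BV} gives $\partial_{z^*}u=\pm\Delta(zu)\pm z\Delta(u)\in B\cdot B$. It remains to use \eqref{Aprime}.

4) If $z$ and $z'$ are coordinates of distinct indices, then $zz'\in Z^2=B^2$, and
\[
\{zz',v\}=\pm\omega(z',v)z\pm\omega(z,v)z'\qquad\text{for }v\in V.
\]
Let a submodule contain $v\neq 0$, and choose $z$ with $\omega(z,v)\neq0$. Then the submodule contains $w=cz'+c'z$ with $c\neq0$. If $z''$ has a third index, then $\{(z')^*z'',w\}=\pm cz''$. So the submodule contains a coordinate. From a coordinate $y$ we obtain any coordinate $y'$ of another index as $\pm\{y^*y',y\}$. Doing this twice, we get all of $V$.
\end{proof}

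\subsection{Linear symmetries}\label{SSsym}

Let $G$ be the group of (even) linear transformations of $V$ preserving $\omega$.

If $p>2$, then $G=\GL(m)$, acting in the standard way on the $x_i$ and contragrediently on the $\xi_i$. If $p=2$, then $G=\Sp(2m)\supset\GL(m)$; here $\A$ is the exterior algebra of $V$, and $\Delta$ is the contraction with $\omega$. In both cases, $G$ acts on $\A$ by automorphisms commuting with $\Delta$, and hence acts on $H$.

Let $H_j=\Span(\bar e_I\mid |I|=j)$. This is the part of $H$ of degree $m-j$ in the $\xi_i$, so it is $\GL(m)$-invariant. Let $E=\K^m$ with basis $u_1,\dots,u_m$, and let the $u_I$ be the corresponding basis of $\Lambda^jE$. For $g\in\GL(m)$, let $g^{(p)}$ be obtained by raising the entries of $g$ to the $p$th power.

\begin{Lemma}\label{LGL}
There is a linear bijection $\theta\colon\Lambda^jE\to H_j$ such that $\theta(u_I)\in\K\bar e_I$ and
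\[
\theta(g^{(p)}t)=\det(g)\,g\,\theta(t)\qquad\text{for all }g\in\GL(m).
\]
In particular, $\theta$ identifies the $\GL(m)$-orbits of lines in $\Lambda^jE$ with those in $H_j$.
\end{Lemma}

\begin{proof}
The weight of $\bar e_I$ in $H_j\otimes\det$ is $p\sum_{i\in I}\varepsilon_i$. This is also the weight of $u_I$ in the Frobenius twist of $\Lambda^jE$. These weights are distinct and form one orbit of the Weyl group. Hence both modules are irreducible with the same highest weight, so they are isomorphic. Finally, the map $g\mapsto g^{(p)}$ is bijective.
\end{proof}

\section{What $\g(h)$ is}

\subsection{The definition}

We call $h\in Z\setminus B$ \emph{admissible} in the following cases:
\begin{enumerate}\itemsep=0pt
\item[] \underline{$p=2$}: $h$ is homogeneous of degree $m$;
\item[] \underline{$p>2$}: $h$ is homogeneous of degree $j(p-1)$ in the $x_i$ and of degree $m-j$ in the $\xi_i$, where $m-j$ is even and $2j<m$.
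\end{enumerate}
For $p=2$, every non-zero class in $H$ has an admissible representative. For $p>2$, the same holds for $H_j$ with $j$ as above. In both cases,
\[
h^2=0\qquad\text{and}\qquad m\leq\deg h<pm-2.
\]

Let $\g(h)$ be the space $B$, with reversed parity if $p>2$, endowed with the bracket
\begin{equation}\label{bracket}
[a,b]_h=(-1)^{|a|}\Delta\big((1+h)ab\big).
\end{equation}

\begin{Proposition}\label{Pemb}
If $h$ is admissible, then $\g(h)$ is a Lie (super)algebra, and the map $a\mapsto(1+h)a$ embeds it in $(\A/\K,\{\cdot,\cdot\})$.
\end{Proposition}

\begin{proof}
Put $\tau=1+h$ and $\sigma=\tau^{-1}=1-h$. Since $\Delta\sigma=0$, the operator
\[
\Delta_\sigma(f):=\tau\Delta(\sigma f)=\Delta(f)+\tau\,(\sigma,f)
\]
differs from $\Delta$ by an odd derivation. Therefore the first line of \eqref{BV} remains true with $\Delta_\sigma$ in place of $\Delta$. For $a,b\in B$, the elements $\tau a$ and $\tau b$ are annihilated by $\Delta_\sigma$, so
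\[
\{\tau a,\tau b\}=(-1)^{|a|}\Delta_\sigma(\tau^2ab)=\tau[a,b]_h.
\]
If $\tau a$ is a constant, then $a\in\K\sigma$. But $\sigma\notin B$, because $1\in B$ and $h\notin B$. So $a=0$.
\end{proof}

\subsection{Warning: $\g(0)$ is not simple}

Formula \eqref{bracket} makes sense for $h=0$, but then $1$ is central. For admissible $h$, the element $1$ is represented in $\A/\K$ by $h$. This is why $h$ can be read off from the filtration we now define.

\subsection{The filtration}

From now on $h$ is admissible. Identify $\g=\g(h)$ with its image in $\A/\K=\bigoplus_{i\geq1}\A^i$. The \emph{leading term} of a non-zero element is its non-zero component of lowest degree. Let $F^i$ be the set of elements of $\g$ with no components of degree less than $i$. Then $F^1=\g$ and $[F^i,F^j]\subset F^{i+j-2}$, where $F^0:=\g$.

For a subspace $M\subset\g$, let $\gr M\subset\A/\K$ be the span of the leading terms of its elements. We have $\dim\gr M=\dim M$. If $M$ is a subalgebra or an ideal of $\g$, then $\gr M$ is a subalgebra or an ideal of $\gr\g$, respectively.

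For $b\in B^i$ with $i\geq 1$, the leading term of $(1+h)b$ is $b$. The leading term of $(1+h)\cdot1$ is $h$. Since $h\notin B$, comparison of dimensions gives
\begin{equation}\label{gr}
\gr\g(h)=\K h\oplus\bigoplus_{i\geq1}B^i.
\end{equation}
In particular, $F^2$ is a subalgebra of codimension $2m$, and it normalizes the line $F^{pm-2}$.

\section{Main steps of the proof}

The aim of this section is the following statement.

\begin{Theorem}\label{Tiso}
Let $h$ and $h'$ be admissible. Then $\g(h)$ is simple. Moreover, $\g(h)\simeq\g(h')$ if and only if the lines $\K\bar h$ and $\K\bar h'$ in $H$ lie in one $G$-orbit.
\end{Theorem}

\subsection{Step 1: $\g(h)$ is simple}

First, $\g$ coincides with its derived algebra. Indeed, in the realization \eqref{bracket}, Lemma \ref{Lhom}.3 gives
\[
[\g,\g]=\Delta(\tau\,B\cdot B)\supset\Delta(\tau\A'),\qquad\text{where }\ \tau\A'=\Big\{u\ \Big|\ \int\sigma u=0\Big\}.
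\]
By Lemma \ref{Lhom}.2, $\int\sigma e_J=-\int he_J\neq0$ for some $J$. Hence $\A=\tau\A'+\K e_J$, and $\Delta(\tau\A')=\Delta\A=B$.

Now let $\mathfrak i\neq0$ be an ideal of $\g$. By \eqref{trans}, the ideal $\gr\mathfrak i$ has non-zero intersection with $V$. By Lemma \ref{Lhom}.4, it contains $V$. The $D_v$ commute with $\Delta$ up to sign. So, by \eqref{Aprime}, for $1\leq i<pm-2$ the ideal $\gr\mathfrak i$ contains
\[
\{V,B^{i+1}\}=\Delta\{V,\A^{i+3}\}=\Delta\A^{i+2}=B^i.
\]
By \eqref{gr}, $\dim\g/\mathfrak i\leq2$. A Lie (super)algebra of dimension at most $2$ that equals its derived algebra is zero. Thus $\mathfrak i=\g$.

\subsection{Step 2: The filtration is intrinsic}

\begin{Lemma}\label{Lfilt}
The only subalgebra of $\g(h)$ that has codimension $2m$ and normalizes a line is $F^2$.
\end{Lemma}

\begin{proof}
Let $\D$ be the graded associative algebra generated by the $D_v$. It is a truncated polynomial (super)algebra like $\A$, and the pairing $\D^i\times\A^i\to\K$, $(P,f)\mapsto Pf$, is non-degenerate. For any basis of $V$, the products of distinct corresponding operators $D_v$ are linearly independent. For a subspace $U\subset V$, write $D_U=\{D_u\mid u\in U\}$.

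Let $M$ be a subalgebra as in the statement, and let $C=\gr M$. For $i=1,2,3$, we have $(\gr\g)^i=B^i$, and $\A^i/B^i\simeq B^{i-2}$ has dimension $\delta_i=0,\,1,\,2m$, respectively. Therefore
\begin{equation}\label{bound}
\text{if a subspace $P\subset\D^i$ annihilates $C^i$, then }\dim B^i/C^i\geq\dim P-\delta_i.
\end{equation}
Put $U=C^1$ and $k=\dim U$. If $k=0$, then $M\subset F^2$, and $M=F^2$ by dimension. We show that $k>0$ implies $\codim M>2m$.

\underline{$0<k<2m$}. Let $W$ be the orthogonal complement of $U$ with respect to $\omega$, so $\dim W=2m-k$. Since $C$ is a subalgebra, $D_U^{i-1}C^i\subset U$. Hence $D_WD_U^{i-1}$ annihilates $C^i$. Fixing one non-zero factor in $W$ or in $U$, we see that
\[
\dim D_WD_U\geq\max(k,2m-k)-1,\qquad \dim D_WD_U^2\geq\binom{k-1}{2}.
\]
If $k\leq m-2$, then \eqref{bound} for $i=1,2$ gives
\[
\codim M\geq(2m-k)+(2m-k-2)\geq2m+2.
\]
If $k\geq m-1$, then \eqref{bound} for $i=1,2,3$ gives
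\[
\codim M\geq(2m-k)+(k-2)+\binom{m-2}{2}-2m=\binom{m-2}{2}-2,
\]
which exceeds $2m$ because $m\geq9$.

\underline{$k=2m$}. Let $\K c$ be the line normalized by $M$, and let $f$ be the leading term of $c$. Suppose $\deg f\geq2$. The elements of $[M,c]\subset\K c$ have no component of degree $\deg f-1$, so $\{V,f\}=0$. This contradicts \eqref{trans}, so $f\in V$.

Now $[M\cap F^3,c]\subset F^2\cap\K c=0$, whence $\{C^3,f\}=0$. Thus $\D^2D_f$ annihilates $C^3$, and \eqref{bound} gives $\codim M\geq\binom{2m-1}{2}-2m>2m$.
\end{proof}

By \eqref{trans}, we have $F^{i+1}=\{y\in F^i\mid[y,\g]\subset F^i\}$ for $i\geq2$. So every isomorphism $\g(h)\to\g(h')$ preserves the filtrations.

\subsection{Step 3: An isomorphism yields an element of $G$}\label{SSnec}

By Step 2, an isomorphism $\g(h)\to\g(h')$ induces a graded isomorphism $\varphi\colon\gr\g(h)\to\gr\g(h')$. Let $g=\varphi|_V$.

The form $\omega$ is $B^2$-invariant by the Jacobi identity in $\A$. Since $\varphi(B^2)=B^2$, the form $\omega(gv,gw)$ is also $B^2$-invariant. By Lemma \ref{Lhom}.4 and Schur's lemma, it equals $\lambda\omega(v,w)$ for some $\lambda\in\K^\times$. Compose $\varphi$ with the automorphism which multiplies the component of degree $i$ by $c^{i-2}$, where $c^2=\lambda$. We may thus assume that $g\in G$.

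Extend $g$ to $\A$. Then $g^{-1}\varphi\colon\gr\g(h)\to\A/\K$ is a graded homomorphism which is the identity on $V$. By \eqref{trans} and induction on the degree, it is the identity on $\gr\g(h)$. So $g(\gr\g(h))=\gr\g(h')$. Since $gB=B$, formula \eqref{gr} shows that $g\bar h\in\K\bar h'$.

\subsection{Step 4: The converse}

Each $g\in G$ is an isomorphism $\g(h)\to\g(gh)$. For $c\in\K^\times$, the map multiplying $B^i$ by $c^{i-2}$ is an isomorphism $\g(h)\to\g(c^{\deg h}h)$. So Theorem \ref{Tiso} will follow from the next lemma, in which we use the realization \eqref{bracket}.

\begin{Lemma}
If $h$ and $h'$ are admissible and $\bar h=\bar h'$, then $\g(h)\simeq\g(h')$.
\end{Lemma}

\begin{proof}
Write $h-h'=\Delta f$. For $p=2$, choose $f$ of degree $m+2$. For $p>2$, the elements $h$ and $h'$ have the same degree $m-j$ in the $\xi_i$; choose $f$ of degree $m-j+1$ in the $\xi_i$, so that $f$ is odd. Set
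\[
T(u)=\Delta(fu)+f\Delta(u)=(h-h')u+(f,u).
\]
The first expression shows that $T$ commutes with $\Delta$, so $TB\subset B$. Since $(f,\cdot)$ is an even derivation, the second one gives
\[
T(ab)=T(a)b+aT(b)-(h-h')ab.
\]
For $p=2$, the operator $T$ raises the degree by $m$. For $p>2$, it raises the degree in the $\xi_i$ by $m-j$. So $\psi=1+T$ is invertible on $B$. The above formulas give
\[
\psi[a,b]_h-[\psi a,\psi b]_{h'}=(-1)^{|a|}\Delta(R),
\]
where
\[
R=T(hab)-T(a)T(b)-h'\big(T(a)b+aT(b)+T(a)T(b)\big).
\]

If $p>2$, every term of $R$ has degree at least $2(m-j)>m$ in the $\xi_i$. So $R=0$.

If $p=2$ and $a$, $b$ are homogeneous, every term of $R$ has degree at least $2m+\deg a+\deg b$. So $R=0$ unless $a$ and $b$ are both constants. In that case they are proportional, and both $[a,b]_h$ and $[\psi a,\psi b]_{h'}$ vanish.
\end{proof}

\section{Pairs of matrices as trivectors}\label{Stri}

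Let $m\geq3n+31$. Denote $3n+31$ of the basis vectors of $E$ by
\[
a_1,a_2,a_3;\qquad y_i,\ z_i,\ z_i'\quad(1\leq i\leq n);\qquad s_l,\ s_l'\quad(1\leq l\leq14).
\]
Let $b_1,\dots,b_{14}$ be the list in which $a_1$, $a_2$, $a_3$ and $a_1+a_2+a_3$ occur $2$, $3$, $4$ and $5$ times, respectively. Define $t(X,Y)\in\Lambda^3E$ by
\begin{equation}\label{tXY}
\begin{split}
t(X,Y)={}&a_1\wedge\sum_iy_i\wedge z_i+a_2\wedge\sum_iy_i\wedge z_i'\\
&+a_3\wedge\sum_{i,k}y_i\wedge(X_{ik}z_k+Y_{ik}z_k')+\sum_lb_l\wedge s_l\wedge s_l'.
\end{split}
\end{equation}
Put $E_0=\Span(a_1,a_2,a_3)$ and $\overline E=E/E_0$. For $\alpha\in E^*$, let $\iota_\alpha$ be the contraction with $\alpha$. We will use the fact that a bivector in the ideal generated by $k$ vectors has rank at most $2k$.

\begin{Lemma}\label{Ltri}
\begin{enumerate}\itemsep=0pt
\item The rank of $\iota_\alpha t(X,Y)$ is at most $6$ if $\alpha|_{E_0}=0$, and at least $10$ otherwise.
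\item The lines $\K t(X,Y)$ and $\K t(X',Y')$ lie in one $\GL(m)$-orbit if and only if $(X,Y)$ and $(X',Y')$ are similar.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $t=t(X,Y)$ and $t'=t(X',Y')$.

1) If $\alpha|_{E_0}=0$, then $\iota_\alpha t\in E_0\wedge E$. Otherwise, $\alpha$ vanishes on at most two of the vectors $a_1$, $a_2$, $a_3$, $a_1+a_2+a_3$. The projection of $E$ onto $\Span(s_l,s'_l)$ along the other basis vectors sends $\iota_\alpha t$ to $\sum\alpha(b_l)s_l\wedge s_l'$, whose rank is at least $2(2+3)$.

2) A linear change of the $y_i$, together with the contragredient change of the $z_i$ and of the $z_i'$, conjugates $X$ and $Y$ and preserves the other terms of \eqref{tXY}. This proves the ``if'' part.

Conversely, let $gt=ct'$ with $c\neq0$. By 1), $gE_0=E_0$; put $g_0=g|_{E_0}$. Modulo $\Lambda^2E_0\wedge E$, the trivector $t$ is an element of $E_0\otimes\Lambda^2\overline E$. It therefore defines a linear map
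\[
\rho\colon\overline E{}^*\longrightarrow E_0\otimes\overline E.
\]
We regard $\rho$ as a representation of the quiver with two vertices and three parallel arrows, and define $\rho'$ from $t'$ in the same way. Then $(g_0\otimes1)\rho\simeq\rho'$, since a scalar can be absorbed by a change of basis at one vertex.

By \eqref{tXY}, $\rho$ is the direct sum of the following representations:
\begin{enumerate}\itemsep=0pt
\item[a)] $K(X,Y)$, of dimension $(n,2n)$, given by the block matrices $(1_n\ 0)$, $(0\ 1_n)$, $(X\ Y)$;
\item[b)] its transpose, of dimension $(2n,n)$;
\item[c)] representations of dimension $(1,1)$, which are classified by the points of $\mathbb P(E_0)$; the points $a_1$, $a_2$, $a_3$, $a_1+a_2+a_3$ occur with multiplicities $4$, $6$, $8$, $10$;
\item[d)] representations of dimensions $(1,0)$ and $(0,1)$, coming from the unused basis vectors.
\end{enumerate}

The first two arrows force any morphism $K(X,Y)\to K(X',Y')$ to have the form $(S,S\oplus S)$. The third arrow then says that $S$ intertwines the two pairs. Hence $K(X,Y)\simeq K(X',Y')$ only if the pairs are similar. Applying the same description to idempotent endomorphisms, we see that the indecomposable summands of a) have dimensions $(i,2i)$. Those of b) therefore have dimensions $(2i,i)$.

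Composition with $g_0\otimes1$ preserves dimensions and indecomposability. By the Krull--Schmidt theorem applied to c), $g_0$ fixes each of four points of $\mathbb P(E_0)$ in general position. So $g_0$ is a scalar, and $\rho\simeq\rho'$. Collecting the summands of dimensions $(i,2i)$, we get $K(X,Y)\simeq K(X',Y')$.
\end{proof}

Let $h(X,Y)$ be the linear combination of the $e_I$ with $|I|=3$ whose class is $\theta(t(X,Y))$, see Lemma \ref{LGL}. Its coefficients have degree $\leq 1$ in the entries of $X$ and $Y$. By \eqref{bracket}, the brackets
\[
[\cdot,\cdot]_{X,Y}:=[\cdot,\cdot]_{h(X,Y)}
\]
satisfy heading 1 of Theorem \ref{Twild}. It remains to check headings 2 and 3.

\section{The answer: The case where $p>2$}\label{Sodd}

Here $G=\GL(m)$. Let $m-j$ be even and $2j<m$. By Theorem \ref{Tiso} and Lemma \ref{LGL}, the $\GL(m)$-orbits of lines in $\Lambda^j\K^m$ parametrize pairwise non-isomorphic simple Lie superalgebras of total dimension $2^{m-1}(p^m-1)$.

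Take $j=3$ and an odd $m\geq3n+31$. Then $h(X,Y)$ is admissible, and Lemma \ref{Ltri}.2 completes the proof of Theorem \ref{Twild} for $p>2$.

\section{The answer: The case where $p=2$}\label{Stwo}

\subsection{Spinors}

Here $G=\Sp(2m)$. The weights of the $\bar e_I$ are $\pm\varepsilon_1\pm\dots\pm\varepsilon_m$, each occurring once. They form one orbit of the Weyl group. So $H$ is the irreducible module with highest weight $\varepsilon_1+\dots+\varepsilon_m$, that is, the spinor module. Thus Theorem \ref{Tspin} is Theorem \ref{Tiso} for $p=2$.

\begin{proof}[Proof of Corollary \ref{Ccount}]
The first claim holds because $\dim\mathbb P(H)-\dim G=r$.

Each of the $2^{2^m}-1$ non-zero $\F_2$-linear combinations $h$ of the $e_I$ defines an $\F_2$-form of $\g(h)$. If two of these forms are isomorphic over $\F_2$, then $g$ and $\lambda$ in Section \ref{SSnec} are defined over $\F_2$. So $\lambda=1$, $g\in\Sp(2m;\F_2)$ and $g\bar h=\bar h'$. Since $|\Sp(2m;\F_2)|<2^{m(2m+1)}$, there are at least $2^r$ isomorphism classes.
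\end{proof}

\subsection{From spinors back to trivectors}

The group $G$ is larger than $\GL(m)$, so we have to check that it does not identify inequivalent trivectors of the form \eqref{tXY}.

\begin{Lemma}\label{LBruhat}
Let $h=h(X,Y)$ and $h'=h(X',Y')$. If the lines $\K\bar h$ and $\K\bar h'$ lie in one $\Sp(2m)$-orbit, then they lie in one $\GL(m)$-orbit.
\end{Lemma}

\begin{proof}
Let $P=\GL(m)\ltimes N$ be the stabilizer of $\Span(\xi_1,\dots,\xi_m)$. The elements of $N$ fix the $\xi_i$ and add linear combinations of them to the $x_i$. So, if $q\in P$ has Levi component $\ell\in\GL(m)$, then
\begin{equation}\label{par}
q\bar h\in\ell\bar h+H_2+H_1+H_0,
\end{equation}
and similarly for $\bar h'$.

Let $w_k$ interchange $x_i$ and $\xi_i$ for all $i\in R:=\{1,\dots,k\}$. It sends $e_I$ to $e_{I\triangle R}$, where $I\triangle R$ is the symmetric difference. The Bruhat decomposition reads $G=\bigcup_{k=0}^mPw_kP$. Hence
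\[
w_kq\bar h\in\K q'\bar h'\qquad\text{for some $k$ and some }q,q'\in P.
\]
If $k=0$, comparison of the components in $H_3$ proves the lemma.

Suppose $k>0$. Let $\ell$ be the Levi component of $q$, and put $t_1=\theta^{-1}(\ell\bar h)$. If $u_I$ occurs in $t_1$, then $\bar e_{I\triangle R}$ occurs in $q'\bar h'$, so $|I\triangle R|\leq3$ by \eqref{par}. This means that $|I\cap R|\geq k/2$. In particular, $k\leq 6$. There are three cases:
\begin{enumerate}\itemsep=0pt
\item[] \underline{$k=1,2$}. Every monomial of $t_1$ contains one of $u_1,\dots,u_k$. So $\iota_\alpha t_1$ has rank at most $4$ whenever $\alpha$ vanishes on these vectors.
\item[] \underline{$k=3,4$}. Every monomial of $t_1$ contains two of $u_1,\dots,u_k$. So $\iota_\alpha t_1$ has rank at most $8$ for every $\alpha$.
\item[] \underline{$k=5,6$}. The trivector $t_1$ involves only $u_1,\dots,u_k$. So $\iota_\alpha t_1$ has rank at most $6$ for every $\alpha$.
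\end{enumerate}
In each case, the rank of $\iota_\alpha t_1$ is at most $8$ on a subspace of $E^*$ of codimension at most $2$. But $t_1$ is, up to a scalar, $\GL(m)$-equivalent to $t(X,Y)$. By Lemma \ref{Ltri}.1, the $\alpha$ for which this rank is at most $8$ form a subspace of codimension $3$. This contradiction shows that $k=0$.
\end{proof}

For any $m\geq3n+31$, the element $h(X,Y)$ is admissible, so the Lie algebra $\g(h(X,Y))$ is simple by Theorem \ref{Tiso}. By the same theorem and Lemmas \ref{LBruhat}, \ref{LGL} and \ref{Ltri}.2,
\[
\g(h(X,Y))\simeq\g(h(X',Y'))\quad\Longleftrightarrow\quad\text{$(X,Y)$ and $(X',Y')$ are similar.}
\]
This completes the proof of Theorem \ref{Twild}.

\end{document}
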